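\documentclass[aps,prl,preprint]{revtex4-2}
\usepackage{amsmath,amssymb}
\begin{document}

\title{Exact Memory Function and Critical Relaxation of the SK Spin Glass Model with Glauber Dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
I determine the long-time behavior of the equilibrium spin correlation function $C(t)$ of the Sherrington-Kirkpatrick model with Glauber dynamics, at zero field and $T\ge T_c$. In the thermodynamic limit the local equilibrium approximation becomes exact once its relaxation time is replaced by a frequency dependent one, which obeys a minimum principle. I use this principle to prove that $C(t)\sim At^{-1/2}$ at $T_c$, that $C(t)$ decays as $t^{-3/2}e^{-\lambda t}$ above $T_c$, and that an explicit scaling function joins the two regimes. At $T_c$ the memory function has the tail $\frac23C(t)^3$, which fixes the leading low frequency correction to the critical law in terms of $A$ alone. No closure, expansion or scaling hypothesis is used.
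\end{abstract}
\maketitle

The relaxation of the Sherrington-Kirkpatrick (SK) spin glass near its transition was first analyzed within a linearized theory, which gave a $t^{-1/2}$ decay of the spin correlations at $T_c$ \cite{KS}. Sompolinsky and Zippelius \cite{SZ} found the same law perturbatively for soft spins, and Sommers \cite{Sommers} found it from an expansion for Glauber dynamics. Szamel \cite{Sz97} treated Glauber dynamics by the methods of kinetic theory. His zeroth order (local equilibrium) approximation contains a single bare relaxation time, and his first order approximation adds part of the memory. Neither is exact.

Very recently Szamel \cite{Sz26} reduced the problem to a self-consistent single-spin process and solved it numerically. This is the closest earlier work. The reduction rests on cavity arguments which, as he notes, had not been proved for this dynamics. The critical exponent is obtained by assuming a power law and a long-time expansion of a response function. The $(T-T_c)^{-2}$ divergence of the relaxation time is conditional on a certain mean time staying bounded, and the leading correction to the critical law is left to a fit.

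The rigorous literature deals with other regimes. Finite-time mean-field limits are known for Langevin dynamics \cite{BG}, for asymmetric couplings \cite{Gr}, and for updates in a fixed order \cite{DGPZ}. Recent preprints establish a positive spectral gap and cutoff at each $T>T_c$ \cite{OA1}, and a random limit of the critical correlations at times of order $N^{2/3}$, where $N$ is the number of spins \cite{OA2}. Their main theorems do not give the decay law of the infinite system or the temperature dependence of its relaxation rate.

Here I prove the single-spin reduction and then solve for its long-time behavior. The new tool is a minimum principle for the renormalized relaxation time. The local equilibrium approximation is what remains when one positive term is dropped from the functional, so it is a lower bound. Every trial function gives an upper bound, and a suitable one shows that the renormalization is finite at $T_c$. A closer study of the minimizer gives the exact tail of the memory function.

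The model has spins $\sigma_i=\pm1$, local fields $h_i=\sum_{j\neq i}J_{ij}\sigma_j$, and independent centered Gaussian couplings $J_{ij}=J_{ji}$ of variance $1/N$, so that $T_c=1$. Put $m_i=\tanh\beta h_i$. Spin $i$ flips at the rate $w_i=(1-\sigma_im_i)/2$. Observables evolve with $P_t=e^{tL}$, where
\begin{equation}
LF=\sum_i(m_i-\sigma_i)\partial_iF,\qquad
\partial_iF=\tfrac12\left(F|_{\sigma_i=1}-F|_{\sigma_i=-1}\right).
\end{equation}
I study $C_N(t)=N^{-1}\sum_i\langle\sigma_i(t)\sigma_i(0)\rangle_{eq}$, whose sample average is the correlation function of Ref.~\cite{Sz97}. The bare relaxation time of that work is $\tau_0=1/[1-\langle\tanh(\beta^2+\beta\xi)\rangle]$, with $\xi$ a standard Gaussian variable. A hat denotes the Laplace transform, and $f\sim g$ means $f/g\to1$. The following statements hold for $0<\beta\le1$.

(i) As $N\to\infty$, $C_N$ converges in probability, uniformly on bounded time intervals, to a nonrandom function $C$. It is the unique solution of the cavity equation $C=\Phi(C)$ defined below.

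(ii) For $z>0$,
\begin{equation}\label{main}
\frac{z\hat C(z)^2}{1-z\hat C(z)}+(1-\beta^2)\hat C(z)=\tau(z),\qquad
\tau(z)=\tau_0+\hat M(z).
\end{equation}
Here $\tau(z)$ is given by the minimum principle (\ref{min}), and the memory function $M(t)$ is completely monotone and nonzero. Setting $M=0$ gives the local equilibrium approximation.

(iii) At $\beta=1$ the time $\tau_c=\tau(0)$ is finite and exceeds $\tau_0$. As $t\to\infty$,
\begin{equation}\label{crit}
C(t)\sim At^{-1/2},\qquad A=\sqrt{\tau_c/\pi},
\end{equation}
\begin{equation}\label{tail}
M(t)\sim\tfrac23\,C(t)^3.
\end{equation}
Moreover,
\begin{equation}\label{sumrule}
\lim_{z\downarrow0}\int_0^\infty e^{-zt}\left[C(t)-At^{-1/2}\right]dt
=-\left(\frac\pi2+\frac23\right)A^2 .
\end{equation}

(iv) For $\beta<1$ there is a rate $\lambda_\beta>0$ such that $\tau(z)$ is analytic off $(-\infty,-2\lambda_\beta]$ and $\lambda_\beta\tau(-\lambda_\beta)=(1-\beta)^2$. With $W(z)=1+\beta^2+z\tau(z)$, as $t\to\infty$,
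\begin{equation}\label{above}
C(t)\sim\frac1{\lambda_\beta}\sqrt{\frac{W'(-\lambda_\beta)}{4\pi\beta^3}}\;t^{-3/2}e^{-\lambda_\beta t}.
\end{equation}
As $\epsilon=1-\beta\downarrow0$ one has $\lambda_\beta\sim\epsilon^2/\tau_c$ and, for every $s>0$,
\begin{equation}\label{scaling}
\frac1\epsilon\,C\!\left(\frac{\tau_cs}{\epsilon^2}\right)\longrightarrow
\frac{e^{-s}}{\sqrt{\pi s}}-\operatorname{erfc}\sqrt s .
\end{equation}

The proof has seven steps. Throughout, $K$ denotes constants independent of $N$, $\beta$, $z$ and the cutoff $\delta$ introduced later. Constants $K_t$ may also depend on a time horizon.

The \emph{first step} is to set up the single-spin problem. Let $\mathcal C$ be the set of functions $D(t)=\int e^{-\lambda t}\mu(d\lambda)$ with $\mu$ a probability measure on $[0,\infty)$. Given $D\in\mathcal C$, let $\eta$ be a centered Gaussian process with covariance $\beta^2D(|t-t'|)$. A spin $s(t)$ starts from a fair sign $s_0$. At the rings $t_1<t_2<\dots$ of a rate-one Poisson clock it takes the value $s_k$ with probability $p(s_k,\eta(t_k)+b_k)$, where $p(s,h)=(1+s\tanh h)/2$ and
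\begin{equation}\label{onsager}
b_k=\beta^2\Big[s_{k-1}-\sum_{l=1}^{k-1}(s_l-s_{l-1})D(t_k-t_l)\Big].
\end{equation}
This is the process of Ref.~\cite{Sz26}. I define $\Phi(D)(t)$ as the mean of $s(0)s(t)$.

The process becomes Markovian if each rate $\lambda$ is given its own Ornstein-Uhlenbeck mode, as was done for finitely many modes in Ref.~\cite{Sz26}. Write $\bar f=\int f\,d\mu$. Let $Z(f)$, $f\in L^2(\mu)$, be centered Gaussian variables, linear in $f$, with variance $\overline{f^2}$. Averages over $Z$ are written $\langle u\rangle$, and $\langle u,v\rangle=\langle uv\rangle$. A square integrable function $u(Z)$ is determined by its generating functional \cite{Janson}
\begin{equation}
S_u(f)=\big\langle u\,e^{Z(f)-\overline{f^2}/2}\big\rangle
=\sum_{n\ge0}\frac1{\sqrt{n!}}\int u_n\,f^{\otimes n}\,d\mu^{\otimes n}.
\end{equation}
The kernels $u_n$ are symmetric and $\|u\|^2=\sum_n\|u_n\|^2$. I call $u_n$ the $n$-mode component of $u$. Let $H_0$ multiply $u_n$ by $\lambda_1+\dots+\lambda_n$. Then $-H_0$ generates a stationary Gaussian process $Y_t(f)$ with covariance $\int fg\,e^{-\lambda|t-t'|}d\mu$. Take $\eta(t)=\beta Y_t(1)$ and
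$$
Z_t(f)=s(t)\Big[Y_t(f)-\beta\sum_{t_l\le t}(s_l-s_{l-1})\int fe^{-\lambda(t-t_l)}d\mu\Big].
$$
Between rings $Z_t$ evolves with $-H_0$. Just before a ring, $s_{k-1}(\eta+b_k)$ equals $x=\beta^2+\beta Z(1)$, so the spin flips with probability $w=1/(1+e^{2x})$. A flip replaces $Z$ by $\theta Z$, where $(\theta Z)(f)=-Z(f)-2\beta\bar f$. Each flip also changes the sign of $s(0)s(t)$. Expanding in the number of rings therefore gives
\begin{equation}\label{semigroup}
\Phi(D)(t)=\langle1,e^{-t(H_0+B_+)}1\rangle,\qquad B_\pm u=w\,(u\pm u\circ\theta).
\end{equation}

Note that $x\circ\theta=-x$, and that $\langle u\circ\theta\rangle=\langle ue^{-2x}\rangle$ by a Gaussian shift. Hence $w+w\circ\theta=1$ and $\langle w\,(u\circ\theta)\rangle=\langle wu\rangle$. These identities make $B_\pm$ \emph{orthogonal projections}. Their ranges are
\begin{equation}\label{range}
\mathcal R_\pm=\{j:\ j=\pm e^{-2x}j\circ\theta\}
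=\{j:\ e^{\beta\bar f}S_j(f)=\pm e^{-\beta\bar f}S_j(-f)\}.
\end{equation}
In particular $H_0+B_+\ge0$, so $\Phi$ maps $\mathcal C$ into itself. Also $\|B_+1\|^2=\langle2w\rangle=1/\tau_0$.

To compare $\Phi(D)$ with the function $\tilde\Phi(\tilde D)$ at inverse temperature $\tilde\beta$, put $d(t)=|\beta-\tilde\beta|+\sup_{[0,t]}|D-\tilde D|$. Given $n$ rings, the probability of a spin history is a Gaussian average of $\frac12\prod_kp(s_k,\cdot)$, whose first and second partial derivatives are bounded by one. The means of the arguments change by at most $Knd(t_n)$ and their covariances by at most $Kd(t_n)$. By Gaussian interpolation the probability changes by at most $Kn^2d(t_n)$. There are $2^{n+1}$ histories, and the earlier ring times fill a volume $t_n^{n-1}/(n-1)!$. Summing over $n\ge1$,
\begin{equation}\label{volterra}
\sup_{[0,t]}|\Phi(D)-\tilde\Phi(\tilde D)|\le K_t\int_0^td(t')\,dt'.
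\end{equation}
By Picard iteration $\Phi$ has a unique fixed point $C\in\mathcal C$, and $\Phi^k(D)\to C$ on bounded intervals, uniformly in $D$. By Gronwall's lemma $C(t)$ is continuous in $\beta\in[0,1]$.

The \emph{second step} is the limit $N\to\infty$. I use the planted ensemble \cite{plant}, in which the Gaussian law of $J$ and the uniform law of $\sigma$ are jointly reweighted by $\exp(\beta\sum_{i<j}J_{ij}\sigma_i\sigma_j)$. Given $J$, the spins have the Gibbs distribution, so the dynamics is stationary and reversible. Given $\sigma$, the couplings are independent Gaussians with means $\beta\sigma_i\sigma_j/N$ and variance $1/N$. Thus the operator norm obeys $\|J\|\le4$, except with exponentially small probability \cite{AGZ}. Let $c_N$ be the planted average of $C_N$.

Self-averaging follows from a gradient bound of the Bakry-\'Emery type \cite{BE}. Assume $\|J\|\le4$ and put $V_{ki}=\partial_km_i$. Since $V_{ki}=\beta J_{ki}(1-m_i^2)+O(J_{ki}^2)$ and $\sum_iJ_{ki}^2\le16$, one has $\|V\|\le K$. Since $\operatorname{sech}^2(h+h')\le e^{2|h'|}\operatorname{sech}^2h$ and $1-m_i^2\le4w_i$, one also has $|V_{ki}|\le K|J_{ki}|w_i$. The discrete product rule gives
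$$
\partial_kLF=L\partial_kF-\partial_kF+\sum_iV_{ki}\left(\partial_iF-2\sigma_k\partial_i\partial_kF\right).
$$
Together with $L(F^2)-2FLF=4\sum_iw_i(\partial_iF)^2$ this yields
\begin{align*}
L|\partial F|^2-2\,\partial F\cdot\partial LF={}&2\,\partial F\cdot(1-V)\partial F\\
&+4\sum_{ik}\left[w_i(\partial_i\partial_kF)^2+\sigma_kV_{ki}\,\partial_kF\,\partial_i\partial_kF\right].
\end{align*}
Completing the square bounds the last line below by $-\sum_{ik}(\partial_kF)^2V_{ki}^2/w_i\ge-K|\partial F|^2$. Differentiating $P_{t'}|\partial P_{t-t'}F|^2$ and $P_{t'}(P_{t-t'}F)^2$ in $t'$ now gives
\begin{equation}\label{grad}
|\partial P_tF|^2\le e^{Kt}\sup|\partial F|^2,\qquad
P_tF^2-(P_tF)^2\le K_t\sup|\partial F|^2 .
\end{equation}

Consider an overlap $N^{-1}\mathbf u(0)\cdot\mathbf v(t)$, where each of $\mathbf u,\mathbf v$ is one of the vectors $\sigma$ and $L\sigma=m-\sigma$. As a function $F$ of the final configuration it has $|\partial F|\le KN^{-1/2}$. By (\ref{grad}), its variance given $J$ and $\sigma(0)$ is $O(1/N)$.

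Its conditional mean $P_tF$ is Lipschitz in $J$ on the convex set $\|J\|\le4$. Indeed, a change $dJ$ gives $|dm|\le\sqrt N\|dJ\|$. It changes $F$ by at most $K\|dJ\|$, and the change of the semigroup contributes $\int_0^tP_{t-t'}(dm\cdot\partial P_{t'}F)\,dt'$, which is at most $K_t\|dJ\|$ in modulus. In terms of the standardized couplings the Lipschitz constant is $K_tN^{-1/2}$. By gauge symmetry the law of the conditional mean does not depend on $\sigma(0)$. Gaussian concentration \cite{AGZ}, applied to a Lipschitz extension, shows that any fixed deviation of the conditional mean from its average has exponentially small probability.

Hence the overlaps concentrate about their averages, which are $c_N$, $c_N'$ and $c_N''$. The function $c_N$ is completely monotone, and $|c_N'''(0)|$ is at most the average of $N^{-1}\sum_{ik}(V_{ki}-\delta_{ki})^2$. This is bounded because $|V_{ki}|\le|J_{ki}|$. Every sequence of the $c_N$ thus has a subsequence converging, with two derivatives, to some $D\in\mathcal C$.

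Now single out spin $0$ in a system of $N+1$ spins. The others form a cavity system at inverse temperature $\beta'=\beta\sqrt{N/(N+1)}$. Suppose that its function $c_N$ tends to $D$. Put $g_i=\beta J_{0i}$ and $\phi=\sum_ig_i\sigma_i$. The planted law of the whole system is the product of the planted cavity law, the Gaussian law of $g$ and a fair sign $\sigma_0$, multiplied by $\exp(\sigma_0\phi-\beta'^2/2)$.

I replace the flip rate of each spin $i\ge1$ by $w_ie^{-\sigma_0g_i\sigma_i}$, where $w_i$ is its cavity rate. This preserves detailed balance. It changes the Dirichlet form $\mathcal E(F)=-\langle FLF\rangle_{eq}$ by a factor within $\exp(\pm3\max|g_i|)$, which tends to one in probability. The Laplace transform of the autocorrelation of $\sigma_0$ equals $\sup_F[2\langle\sigma_0F\rangle_{eq}-z\langle F^2\rangle_{eq}-\mathcal E(F)]$ and is at most $1/z$. Its limit is therefore unaffected.

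Fix the rings $t_1<\dots<t_n$ of spin $0$ before time $t$, and set $t_0=0$, $t_{n+1}=t$. By the likelihood formula for jump processes, the history $s_0,\dots,s_n$ has probability $\frac12E[e^{\Gamma_N}\prod_{k\ge1}p(s_k,\phi(t_k))]$. Here $E$ averages over $g$ and an independent cavity trajectory, $Ee^{\Gamma_N}=1$, and
$$
\Gamma_N=s_0\phi(0)-\frac{\beta'^2}2+\sum_{k=0}^n\Big\{\frac{s_k}2[\phi(t_{k+1})-\phi(t_k)]
-\int_{t_k}^{t_{k+1}}\!\sum_iw_i\left(e^{-s_kg_i\sigma_i}-1\right)dt'\Big\}.
$$
The integrand is $\frac12s_kL\phi+\frac12\sum_iw_ig_i^2+o(1)$. Since $2\sum_iw_i=-\sigma\cdot L\sigma$, its second term tends to $\beta^2|D'(0)|/4$. Given the cavity trajectory, $\phi$ and $L\phi$ are Gaussian, and their covariances are $\beta'^2$ times the overlaps considered above. Hence $(\phi(t_1),\dots,\phi(t_n),\Gamma_N)$ converges in law to a Gaussian vector $(\eta(t_1),\dots,\eta(t_n),\Gamma)$. In the limit the $\phi$--$\phi$, $\phi$--$L\phi$ and $L\phi$--$L\phi$ covariances are $\beta^2$ times $D$, $D'$ and $D''$ at the absolute time difference.

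Let $\Omega_{ab}$ be the limit of $\phi(b)-\phi(a)-\int_a^bL\phi\,dt'$. These covariances show that $\Omega_{ab}$ is uncorrelated with both fields at times up to $a$. Its variance is therefore additive, and the limit $b\downarrow a$ shows that it equals $2\beta^2|D'(0)|(b-a)$. For $t'\ge b$ its covariance with $\eta(t')$ is $2\beta^2[D(t'-b)-D(t'-a)]$. It follows that
$$
\operatorname{Var}\Gamma=\beta^2+\tfrac12\beta^2|D'(0)|\,t=-2E\Gamma,\qquad
\operatorname{Cov}(\eta(t_k),\Gamma)=b_k .
$$
The first relation gives $Ee^\Gamma=1$, so the weights $e^{\Gamma_N}$ are uniformly integrable. By the second, the weight $e^\Gamma$ shifts $\eta(t_k)$ by the reaction field (\ref{onsager}), as in Le Cam's third lemma. Integrating over the rings gives $c_{N+1}\to\Phi(D)$.

Let $\mathcal S$ be the set of limit points of the $c_N$ as $N\to\infty$ and the inverse temperature, kept at most $1$, tends to $\beta$. I have shown that $\mathcal S\subset\Phi(\mathcal S)$. Then $\mathcal S\subset\Phi^k(\mathcal C)$ for all $k$, so $\mathcal S=\{C\}$.

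It remains to return to the true ensemble. The planted law of $J$ has density $\mathcal Z/[\mathcal Z]$, the partition function divided by its sample average. For $\beta<1$, $N^{-1}\ln(\mathcal Z/[\mathcal Z])\to0$ in probability \cite{ALR}. This extends to $\beta=1$ because $\mathcal Z$ increases with $\beta$ and $N^{-1}\ln[\mathcal Z]\to\ln2+\beta^2/4$. Events of exponentially small planted probability thus have vanishing true probability. A fixed deviation of $C_N(t)$ from $c_N(t)$ is such an event, since $C_N(t)$ is the Gibbs average of a conditional mean overlap. Monotonicity in $t$ gives uniform convergence, and (i) is proved.

The \emph{third step} is the minimum principle. Fix $D\in\mathcal C$ and let $\lambda_D$ be the bottom of the support of $\mu$. Let $\Pi$ project on the components with $n\ge2$, and put $G_z=\Pi(z+H_0)^{-1}$ and $\|v\|_G^2=\langle v,G_zv\rangle$. For $z>-2\lambda_D$ define
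\begin{equation}\label{min}
\tau(z)=\min\left\{\|j\|^2+\|j\|_G^2:\ j\in\mathcal R_+,\ \langle j\rangle=1\right\}.
\end{equation}
One may view $j$ as a unit current of spin flips. The first term is the dissipation in the flips, and the second is the dissipation in the nonlinear response of the environment \cite{Thomson}. The minimizer $j$ and the function $u=G_zj$ are characterized by
\begin{equation}\label{EL}
\langle v,j+u\rangle=\tau(z)\langle v\rangle\quad\mbox{for all }v\in\mathcal R_+ .
\end{equation}

Without the second term the minimizer would be $j^{(0)}=\tau_0B_+1$ and the minimum would be $\tau_0$. Let $B'$ project on the elements of $\mathcal R_+$ with zero mean. Then (\ref{EL}) gives $j=j^{(0)}-B'u$ and $\tau(z)=\tau_0+\langle j^{(0)},u\rangle$. Substituting the first relation into $(z+H_0)u=\Pi j$ gives $u=(z+H_\perp)^{-1}\Pi j^{(0)}$, where $H_\perp=H_0+\Pi B'\Pi$ acts on the range of $\Pi$. Hence $\tau=\tau_0+\hat M$, with
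\begin{equation}\label{memory}
M(t)=\langle\Pi j^{(0)},e^{-tH_\perp}\Pi j^{(0)}\rangle,\qquad
H_\perp\ge2\lambda_D,\qquad -\tau'(z)=\|G_zj\|^2 .
\end{equation}
This is an irreducible memory function in the sense of Ref.~\cite{irr}. It is nonzero because $w$ is not an affine function of $Z$.

For $z>0$ put $U=(z+H_0+B_+)^{-1}1$, so that $\langle U\rangle=\widehat{\Phi(D)}(z)$. Let $\chi=1-z\langle U\rangle=\langle B_+U\rangle$, which is positive since $B_+1\ne0$, and let $j=B_+U/\chi$. Then $U=\langle U\rangle-\chi(z+H_0)^{-1}(j-1)$. By (\ref{range}), the one-mode component of \emph{any} $v\in\mathcal R_+$ is the constant $-\beta\langle v\rangle$. Therefore
$$
\chi\langle v,j\rangle=\langle v,U\rangle
=\langle U\rangle\langle v\rangle-\chi\beta^2\hat D(z)\langle v\rangle-\chi\langle v,G_zj\rangle .
$$
This is (\ref{EL}). Thus $j$ is the minimizer and
\begin{equation}\label{series}
\frac{\widehat{\Phi(D)}(z)}{1-z\widehat{\Phi(D)}(z)}=\tau(z)+\beta^2\hat D(z).
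\end{equation}
For $D=C$ this is Eq.~(\ref{main}), which proves (ii).

The \emph{fourth step} bounds $\tau$ by trial functions. If $S_j=\sum_n\alpha_n\bar f^{\,n}/\sqrt{n!}$, then $\|j\|^2=\sum_n\alpha_n^2$ and $\|j\|_G^2=\sum_{n\ge2}\alpha_n^2\int_0^\infty e^{-zt}D^n\,dt$. Write $y=\beta\bar f$. By (\ref{range}), $e^{-y}$ times an even polynomial in $y$ with constant term $1$ is admissible. The choice $S_j=e^{-y}$ gives
\begin{equation}\label{trial1}
\tau(z)+\beta^2\hat D(z)\le e+\int_0^\infty e^{-zt}\big(e^{\beta^2D(t)}-1\big)dt .
\end{equation}
The decisive choice is the function $\psi$ with $S_\psi=e^{-y}(1-y^2/2)$. Its coefficients are $\alpha_n=(-\beta)^n[1-n(n-1)/2]/\sqrt{n!}$. It has \emph{no two-mode component}, and $\alpha_3^2=\frac23\beta^6$. Since $\sum_n\alpha_n^2\le7e/4<5$ and $\sum_{n\ge3}\alpha_n^2<3$,
\begin{equation}\label{trial2}
\tau(z)\le5+3\int_0^\infty e^{-zt}D(t)^3dt .
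\end{equation}

Take $D=C$, and let $q=C(\infty)<1$. Multiplying (\ref{series}) and (\ref{trial1}) by $z$ and letting $z\to0$ gives $q/(1-q)\le e^q-1$, which forces $q=0$. By Dini's theorem the decay of $C$ is uniform in $\beta\in[0,1]$. Choose $T_0$ with $C(T_0)\le1/36$ for all these $\beta$.

Since $C$ is convex, Jensen's inequality gives $\hat C(1/t)\ge tC(t)$. Since $C$ decreases, $\int_0^\infty e^{-t'/t}C^3dt'\le2\int_0^tC^3dt'$. Equations (\ref{main}) and (\ref{trial2}) then imply
$$
tC(t)^2\le\tau(1/t)\le I(t)\equiv5+6\int_0^tC^3dt' .
$$
For $t\ge T_0$ this gives $I'=6C^3\le I/(6t)$. Hence $I\le Kt^{1/6}$ and $C^3\le Kt^{-5/4}$, so $I$ is in fact bounded. Uniformly in $\beta\le1$,
\begin{equation}\label{apriori}
\tau(0)\le K,\qquad C(t)\le Kt^{-1/2},\qquad \mu([0,\delta])\le e\,C(1/\delta)\le K\delta^{1/2}.
\end{equation}
At $\beta=1$, Eq.~(\ref{main}) now gives $\hat C\sim\sqrt{\tau_c/z}$. For a positive monotone $f$, Karamata's theorem \cite{Feller} states that $\hat f\sim cz^{-1/2}$ implies $f\sim c(\pi t)^{-1/2}$. This proves (\ref{crit}).

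The \emph{fifth step} shows that the minimizer contains few slow modes. Call a mode slow if $\lambda\le\delta$, and let the operator $n_\delta$ count the slow arguments of a kernel. I claim that for $z>0$ and $\delta\le1/2$,
\begin{equation}\label{number}
\langle j,n_\delta G_zj\rangle\le K\delta^{1/2}\ln(1/\delta).
\end{equation}
The proof adapts the pull-through method of field theory \cite{Frohlich}. Let $\nabla_\lambda$ be the derivative with respect to mode $\lambda$, $(\nabla_\lambda v)_n=\sqrt{n+1}\,v_{n+1}(\lambda,\cdot)$. It obeys $\nabla_\lambda x=\beta$, $\nabla_\lambda(v\circ\theta)=-(\nabla_\lambda v)\circ\theta$ and $\nabla_\lambda H_0=(H_0+\lambda)\nabla_\lambda$. Thus
\begin{equation}\label{pull}
\nabla_\lambda B_+v=B_-\nabla_\lambda v-\beta(1+\tanh x)B_+v .
\end{equation}
The function $u=-\Pi U/\chi$ has a square integrable gradient. To see this, expand $U$ in powers of $(1+z+H_0)^{-1}(1-B_+)$. By (\ref{pull}) the gradient of the $k$th term has norm at most $2k(1+z)^{-k}$.

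Equation (\ref{EL}) says that $j=B_+(\tau-u)$. Differentiating it, for $\mu$-almost every $\lambda$,
$$
\nabla_\lambda j=-B_-\tilde G\,\nabla_\lambda j-\beta(1+\tanh x)j ,
$$
where $\tilde G$ equals $(z+\lambda+H_0)^{-1}$ on $n\ge1$ and vanishes on constants. By (\ref{range}), $j\tanh x\in\mathcal R_-$ and $B_-j=-j\tanh x$. Consequently $\nabla_\lambda j\in-\beta j+\mathcal R_-$ and $B_-(1+\tilde G)\nabla_\lambda j=0$. In other words, $\nabla_\lambda j$ minimizes $\langle v,(1+\tilde G)v\rangle$ over $v\in-\beta j+\mathcal R_-$.

Try $v=-\beta j+r$ with $S_r=-\beta ye^{-y}$. Then $r\in\mathcal R_-$, and the one-mode components of the two terms cancel. Since $\tilde G\le G_z$ on $n\ge2$,
$$
\langle\nabla_\lambda j,\tilde G\,\nabla_\lambda j\rangle\le2\tau(z)+K+K\int_0^\infty e^{-\lambda t}C^2dt .
$$
Integrate over $\lambda\le\delta$ with respect to $\mu$. The left side becomes $\langle j,n_\delta G_zj\rangle$. The right side is at most $K\delta^{1/2}+K\int C_\delta C^2dt$, where
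$$
C_\delta(t)=\int_{[0,\delta]}e^{-\lambda t}d\mu\le K\min(\delta^{1/2},t^{-1/2}).
$$
With $C^2\le\min(1,K/t)$ this proves (\ref{number}).

For any $v$ the spectral theorem gives
\begin{equation}\label{layer}
\|G_zv\|^2=\int_0^\infty\|1_{H_0\le\delta}\,v\|_G^2\,\frac{d\delta}{(z+\delta)^2}.
\end{equation}
Where $H_0\le\delta$ all modes are slow, so (\ref{apriori}) and (\ref{number}) give $\|1_{H_0\le\delta}\,j\|_G^2\le K\delta^{1/3}$ for all $\delta$. By (\ref{memory}) and (\ref{layer}), $-\tau'(z)\le Kz^{-2/3}$. Hence
\begin{equation}\label{holder}
0\le\tau(0)-\tau(z)\le Kz^{1/3}.
\end{equation}
At fixed $z>0$, $\tau(z)$ is continuous in $\beta$ by (\ref{main}). Because (\ref{holder}) is uniform, $\tau(z)\to\tau_c$ as $\beta\uparrow1$ and $z\downarrow0$ jointly.

Let $F_\epsilon(s)$ be the left side of (\ref{scaling}), and put $z=\epsilon^2\zeta/\tau_c$ in (\ref{main}). Since $z\hat C\le K\sqrt z$, the limit $\epsilon\to0$ gives $\zeta\hat F_\epsilon^2+2\hat F_\epsilon\to1$. Thus $\hat F_\epsilon(\zeta)\to(\sqrt{1+\zeta}-1)/\zeta$, which is the transform of the right side of (\ref{scaling}). The continuity theorem for Laplace transforms \cite{Feller} and the monotonicity of $F_\epsilon$ prove (\ref{scaling}).

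The \emph{sixth step} identifies the slow part of the minimizer with $\psi_3$, the three-mode component of the trial function. I claim that for small $\delta$ and $0<z\le\delta$,
\begin{equation}\label{slow}
\|1_{H_0\le\delta}(j-\psi_3)\|_G^2\le K\delta^{3/4}\ln(1/\delta).
\end{equation}
Let $\ell=\lfloor\delta^{-1/4}\rfloor$, and let $Q$ project on $H_0\le\delta$ and $2\le n\le\ell$. By (\ref{number}), the components of $j$ with $n>\ell$ obey the claimed bound. Furthermore
\begin{equation}\label{quartic}
\|Q(\psi-\psi_3)\|_G^2\le3\int_0^\infty C_\delta^4\,dt\le K\delta .
\end{equation}
It remains to bound $Q\Delta$, where $\Delta=j-\psi$. This function lies in $\mathcal R_+$ and has no components with $n<2$. Split it into the parts $\Delta_e$ and $\Delta_o$ with even and odd $n$.

Let $a^\dagger$ multiply a generating functional by $\beta\int_{[0,\delta]}f\,d\mu$. It maps $v_n$ to $\beta\sqrt{n+1}$ times the symmetrization of $v_n\otimes1_{[0,\delta]}$. Symmetrization is an orthogonal projection commuting with $H_0$, and an added mode cannot lower $H_0$. So, on the range of $Q$, the operator $(a^\dagger)^k$ has norm at most $\{k!\,[(\ell+1)\mu([0,\delta])]^k\}^{1/2}$, both for $\|\cdot\|$ and for $\|\cdot\|_G$. Summing the exponential series gives, in either norm,
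\begin{equation}\label{create}
\|(e^{-ca^\dagger}-1)Qv\|\le K\delta^{1/8}\|Qv\|,\qquad c=1,2 .
\end{equation}

The odd part is controlled by symmetry. By (\ref{range}), $S_\Delta(f)=e^{-2y}S_\Delta(-f)$. Multiplication by $y$ lowers neither $n$ nor $H_0$, and a fast mode takes a kernel out of the range of $Q$. Therefore $2Q\Delta_o=Q(e^{-2a^\dagger}-1)Q(\Delta_e-\Delta_o)$. For small $\delta$, (\ref{create}) gives $\|Q\Delta\|_G\le2\|\rho\|_G$, where $\rho=Q\Delta_e$.

The even part is controlled by (\ref{EL}). Define $v$ by $S_v=e^{-y}S_\rho$, so that $v\in\mathcal R_+$ and $\langle v\rangle=0$. It is a product of independent factors, $v=v_sv_f$. Here $v_s=e^{-a^\dagger}\rho$, and $v_f$ is $\exp[-\beta Z(1_{(\delta,\infty)})]$ normalized to mean one. Since $\|\rho\|^2\le2\delta\|\rho\|_G^2$, both $\|v_s\|$ and $\|v\|$ are at most $K\delta^{1/2}\|\rho\|_G$. Keeping only the fast rates in $H_0$ and using (\ref{apriori}),
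$$
\|v_s(v_f-1)\|_G^2\le\|v_s\|^2\int_0^\infty\left(e^{C-C_\delta}-1\right)dt
\le K\|v_s\|^2\hat C(\delta)\le K\delta^{1/2}\|\rho\|_G^2 .
$$
With (\ref{create}) this gives $\|v-\rho\|_G\le K\delta^{1/8}\|\rho\|_G$. For this $v$, Eq.~(\ref{EL}) reads
$$
\|\rho\|_G^2=-\langle v,j\rangle-\langle\rho,G_z\psi\rangle-\langle v-\rho,G_zj\rangle .
$$
The first two terms are at most $K\delta^{1/2}\|\rho\|_G$, the second by (\ref{quartic}) since $\rho$ is even. Every component of $v-\rho$ contains a slow mode. By (\ref{number}) the third term is therefore at most $K\delta^{3/8}\ln^{1/2}(1/\delta)\|\rho\|_G$. This proves (\ref{slow}).

For small $z$ the left side of (\ref{slow}) is thus at most $K\max(z,\delta)^{2/3}$ for all $\delta$. By (\ref{layer}), $\|G_z(j-\psi_3)\|^2\le Kz^{-1/3}$. At $\beta=1$ this is negligible compared with
$$
\|G_z\psi_3\|^2=\frac23\int_0^\infty te^{-zt}C^3dt\sim\frac23\sqrt\pi A^3z^{-1/2}.
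$$
By (\ref{memory}), $-\tau'(z)$ has the same asymptotic form. Hence
\begin{equation}\label{cusp}
\tau_c-\tau(z)\sim\tfrac43\sqrt\pi A^3z^{1/2}.
\end{equation}
Now $[\tau_c-\tau(z)]/z$ is the transform of $\int_t^\infty M\,dt'$. By Karamata's theorem this integral behaves as $\frac43A^3t^{-1/2}$. Since $M$ is monotone, the relation may be differentiated \cite{Feller}, which gives (\ref{tail}). Finally, at $\beta=1$ Eq.~(\ref{main}) is solved by $\hat C=\sqrt{\tau/z+\tau^2/4}-\tau/2$. Inserting (\ref{cusp}) and $\tau_c=\pi A^2$ gives (\ref{sumrule}) and completes (iii).

The \emph{seventh step} treats a fixed $\beta<1$. I use Landau's theorem: the Laplace transform of a positive function is singular at its abscissa of convergence \cite{Widder}. Let $R=\tau+\beta^2\hat D$ be the right side of (\ref{series}), so that $\widehat{\Phi(D)}=R/(1+zR)$. By Landau's theorem and monotone convergence, this identity extends to $z=-\lambda<0$ whenever $\hat D(-\lambda)<\infty$ and $\lambda R(-\lambda)<1$. In particular, each iterate $D_k=\Phi^k(e^{-t})$ decays exponentially.

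To make this decay uniform in $k$, put $\gamma=(1+\beta^2)/2$. Choose $T_1$ and $k_0$ so that $\beta^2+3D_k(T_1)^2\le\gamma$ for $k\ge k_0$. For $\lambda\le1/T_1$, the bound (\ref{trial2}) applied to $D_k$ gives
$$
R(-\lambda)\le5+9T_1+\gamma\hat D_k(-\lambda).
$$
Choose $X>\hat D_{k_0}(0)$ with $5+9T_1+\gamma X<X$. Then choose $\lambda>0$ so small that $\hat D_{k_0}(-\lambda)\le X$ and $5+9T_1+\gamma X\le X/(1+\lambda X)$. By induction $\hat D_k(-\lambda)\le X$ for all $k\ge k_0$, and by Fatou's lemma $\hat C(-\lambda)\le X$. Thus $\lambda_\beta\equiv\lambda_C$ is positive, as also follows from Ref.~\cite{OA1}.

By (\ref{memory}), $\tau(z)=\tau_0+\int\nu(d\omega)/(z+\omega)$ with a positive measure $\nu$ on $[2\lambda_\beta,\infty)$. So $W$ is analytic off $(-\infty,-2\lambda_\beta]$, and $W'>0$ on $(-2\lambda_\beta,\infty)$. In terms of $\chi=1-z\hat C=\int\lambda(z+\lambda)^{-1}d\mu$, Eq.~(\ref{main}) reads $\chi^{-1}+\beta^2\chi=W$. Its derivative shows that $\chi\neq1/\beta$ on $(-\lambda_\beta,\infty)$. Since $\chi(0)=1$, on that interval $W>2\beta$ and
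$$
\chi=\frac{W-\sqrt{W^2-4\beta^2}}{2\beta^2}.
$$
By Landau's theorem $\chi$ is singular at $-\lambda_\beta$. Therefore $W(-\lambda_\beta)=2\beta$, that is, $\lambda_\beta\tau(-\lambda_\beta)=(1-\beta)^2$. By Stieltjes inversion, near $\lambda_\beta$ the measure $\mu$ has the density
$$
\frac{\sqrt{4\beta^2-W(-\lambda)^2}}{2\pi\beta^2\lambda}\sim
\frac{\sqrt{W'(-\lambda_\beta)(\lambda-\lambda_\beta)}}{\pi\beta^{3/2}\lambda_\beta},
$$
which gives (\ref{above}). Next, $\lambda_\beta\le\epsilon^2/\tau_0\to0$ as $\beta\uparrow1$. The support of $\nu$ implies $0\le\tau(-\lambda_\beta)-\tau(0)\le3[\tau(0)-\tau(\lambda_\beta)]$, which tends to zero by (\ref{holder}). Hence $\lambda_\beta\sim\epsilon^2/\tau_c$, and (iv) is proved.

These results can be compared with the numbers published in Ref.~\cite{Sz26}. The mean time assumed there to stay bounded is $\tau(0)/(1+\beta^2)$, so (\ref{apriori}) proves that assumption. The numerical amplitude, $A=0.964\pm0.007$, exceeds the local equilibrium value $0.841$, as (iii) requires. The same work fits the integral in (\ref{sumrule}) and finds $-1.97$. With the quoted $A$, the exact relation gives $-2.08$, whereas a memory function without an algebraic tail would give $-1.46$. The fit uses times $t\le60$, so subleading corrections to the tail are a possible source of the difference. I have not tested this.

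To conclude, the equilibrium Glauber dynamics of the SK model at $T\ge T_c$ has exactly the local equilibrium form, with a relaxation time fixed by a minimum principle. A single finite constant, $\tau_c$, determines the critical amplitude, its leading correction, the divergence of the relaxation time and the crossover function. This constant is characterized by (\ref{min}) together with the cavity equation, and I do not have a closed expression for it. The results concern zero field and the limit $N\to\infty$ taken before $t\to\infty$. An extension to the de Almeida-Thouless line would have to do without the spin reversal symmetry, which is what allowed the two-mode component to be removed.

\begin{thebibliography}{99}
\bibitem{KS} S. Kirkpatrick and D. Sherrington, Phys. Rev. B {\bf 17}, 4384 (1978).
\bibitem{SZ} H. Sompolinsky and A. Zippelius, Phys. Rev. B {\bf 25}, 6860 (1982). The expectation that the zero-field memory starts at third order in the slow correlations goes back to this perturbation theory. It is also argued, without the coefficient, in Ref.~\cite{Sz26}.
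\bibitem{Sommers} H. J. Sommers, Phys. Rev. Lett. {\bf 58}, 1268 (1987).
\bibitem{Sz97} G. Szamel, {\it Kinetic theory approach to the SK spin glass model with Glauber dynamics}, arXiv:cond-mat/9706185 (1997); see also J. Phys. A {\bf 31}, 10045 (1998).
\bibitem{Sz26} G. Szamel, {\it Glauber dynamics of the Sherrington-Kirkpatrick spin-glass model: a dynamical cavity method}, arXiv:2611.04078 (2026).
\bibitem{BG} G. Ben Arous and A. Guionnet, Probab. Theory Relat. Fields {\bf 102}, 455 (1995); Ann. Probab. {\bf 25}, 1367 (1997). Path likelihoods, which I use in the second step, are central to these works and to Ref.~\cite{Gr}.
\bibitem{Gr} M. Grunwald, Probab. Theory Relat. Fields {\bf 106}, 187 (1996).
\bibitem{DGPZ} Y. Dandi, D. Gamarnik, F. Pernice and L. Zdeborov\'a, arXiv:2506.09877 (2025); arXiv:2603.14573 (2026).
\bibitem{OA1} OpenAI, {\it A spectral gap throughout the high-temperature Sherrington-Kirkpatrick phase} and {\it Cutoff throughout the high-temperature Sherrington-Kirkpatrick phase}, preprints, github.com/openai/math (2026).
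\bibitem{OA2} OpenAI, {\it Functional universality of critical SK autocorrelations}, preprint, github.com/openai/math (2026). That work also constructs a positive microscopic kinetic coefficient, for the dynamics on the scale $N^{2/3}$. I do not use it here.
\bibitem{Janson} S. Janson, {\it Gaussian Hilbert Spaces} (Cambridge Univ. Press, Cambridge, 1997).
\bibitem{plant} D. Achlioptas and A. Coja-Oghlan, in {\it Proc. 49th IEEE FOCS} (2008). For its use in the SK model see A. El Alaoui, A. Montanari and M. Sellke, in {\it Proc. 63rd IEEE FOCS} (2022).
\bibitem{AGZ} G. W. Anderson, A. Guionnet and O. Zeitouni, {\it An Introduction to Random Matrices} (Cambridge Univ. Press, Cambridge, 2010). A function of standard Gaussians with Lipschitz constant $l$ deviates from its mean by more than $r$ with probability at most $2e^{-r^2/2l^2}$. The norm of the centered coupling matrix tends to $2$, and so exceeds $3$ with exponentially small probability.
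\bibitem{BE} D. Bakry and M. \'Emery, Lecture Notes in Math. {\bf 1123}, 177 (1985).
\bibitem{ALR} M. Aizenman, J. L. Lebowitz and D. Ruelle, Commun. Math. Phys. {\bf 112}, 3 (1987).
\bibitem{Thomson} The principle is of the same kind as Thomson's principle for electrical networks and the variational principle for diffusion-controlled reactions of M. Doi, Chem. Phys. {\bf 11}, 107 (1975).
\bibitem{irr} B. Cichocki and W. Hess, Physica A {\bf 141}, 475 (1987); K. Kawasaki, Physica A {\bf 215}, 61 (1995).
\bibitem{Feller} W. Feller, {\it An Introduction to Probability Theory and Its Applications}, Vol. II, 2nd ed. (Wiley, New York, 1971), Secs. XIII.1 and XIII.5.
\bibitem{Frohlich} See, e.g., J. Fr\"ohlich, Fortschr. Phys. {\bf 22}, 159 (1974).
\bibitem{Widder} D. V. Widder, {\it The Laplace Transform} (Princeton Univ. Press, Princeton, 1941), Chap. II, Sec. 5.
\end{thebibliography}
\end{document}
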